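# Anomalous dissipation in the ideal limit of the unforced MHD system

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper has two aims. The first is to prove anomalous dissipation for the incompressible MHD system on $\mathbb T^3$, with equal viscosity and resistivity $\nu$, no external force, and an initial datum independent of $\nu$. We give an explicit datum, Lipschitz up to a factor $|\log r|^p$ with any $p>2$, whose solution dissipates an amount of energy bounded from below on every time interval, along the whole limit $\nu\to0^+$. The datum is a vertical perturbation of a planar Alfvén state, and any continuous vertical perturbation for which $u_3-b_3$ is non-constant produces anomalous dissipation in finite time. The second aim is to show that the exponent is optimal for this class of data: there is no anomalous dissipation when $p=2$. The proofs rest on the Elsässer formulation and on a multiscale test function adapted to the streamlines.

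**2020 Mathematics Subject Classification:** 35Q35 (primary); 76W05, 76F02, 35B25, 35Q49 (secondary).

**Keywords:** MHD system; ideal limit; anomalous dissipation; Elsässer variables; weak Sard property.

## 1 Introduction

In most astrophysical plasmas, viscosity and resistivity are extremely small, and one is tempted to neglect them. The theory of MHD turbulence postulates, on the contrary, that energy is dissipated at a rate which does not vanish with these coefficients. This postulate, often called the *zeroth law*, is supported by simulations of freely decaying flows [20].

This article studies the zeroth law for the unforced system
$$
\begin{cases}
\partial_tu+\operatorname{div}(u\otimes u-b\otimes b)+\nabla\pi=\nu\Delta u\\
\partial_tb+\operatorname{div}(u\otimes b-b\otimes u)=\nu\Delta b\\
\operatorname{div}u=\operatorname{div}b=0,
\end{cases}\tag{1.1}
$$
set in $\mathbb R_+\times\mathbb T^3$, where $\mathbb T=\mathbb R/\mathbb Z$. Here $u$ is the velocity, $b$ the magnetic field and $\pi$ the total pressure. The energy dissipated between two times is
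$$
D_\nu(t_1,t_2)=\nu\int_{t_1}^{t_2}\big(\|\nabla u\|_{L^2}^2+\|\nabla b\|_{L^2}^2\big)\,dt .
$$
The question is whether a fixed initial datum can give $\liminf_{\nu\to0^+}D_\nu(0,T)>0$. We show that it can. To the best of our knowledge, no unforced example was known.

### 1.1 Remarks concerning the ideal limit

#### 1.1.1 Previous results

For regular data, the answer is negative as long as the ideal solution remains Lipschitz. Cobb and Fanelli [11] prove a quantitative result of this type for planar, rotating, slightly non-homogeneous fluids with data in $H^s$, $s>2$. Their work is our starting point. Near a strong magnetic field in the whole space, the ideal limit can be controlled globally in time [17]. Smooth ideal solutions may blow up, since they do so for the Euler equations (see [2] and the references therein), but blow-up alone does not imply dissipation.

Ideal solutions conserve energy above an Onsager-type regularity threshold [10]. Convex integration gives rough solutions which do not [5, 15]. These are not obtained as limits of Leray solutions of (1.1).

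Anomalous dissipation is now known for passive scalars advected by suitably designed fields [4, 9, 12, 13]. Through flows depending on two space variables, it is also known for the Navier-Stokes equations *with a force* [8]. Without force, Jeong and Yoneda [18] obtained lower bounds which vanish with $\nu$, for data depending on $\nu$.

The closest work to ours is that of Johansson and Sorella [19]. They construct autonomous planar fields of class $C^\gamma$, $\gamma<1$, which dissipate a suitable scalar along a sequence of diffusivities, and they apply this to the forced Navier-Stokes equations. We share with [19] the use of a planar field violating the *weak Sard property* of Alberti, Bianchini and Crippa [1].

#### 1.1.2 The Elsässer variables

In the variables $\alpha=u+b$ and $\beta=u-b$ of [14], which are also central in [11], system (1.1) reads
$$
\begin{cases}
\partial_t\alpha+(\beta\cdot\nabla)\alpha+\nabla\pi=\nu\Delta\alpha\\
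\partial_t\beta+(\alpha\cdot\nabla)\beta+\nabla\pi=\nu\Delta\beta .
\end{cases}\tag{1.2}
$$
It is classical that any divergence-free solution $\alpha$ of the heat equation solves (1.2) with $\beta=0$. These are the Alfvén states. If $\alpha$ is independent of $x_3$, one can add a vertical field $\beta$, which is stirred by $\alpha$ and does not act back. The Lorentz force thus does the job of the external force in [8, 19].

There is a price to pay. The stirring field is smoothed by the heat flow at scale $\sqrt\nu$, which is exactly the scale where dissipation must occur. Results on passive scalars with a prescribed drift therefore do not apply.

### 1.2 The mechanism of dissipation

Our planar field is the sum of two orthogonal shear flows. Its stream function is a version of Grinberg's form [16] of Whitney's counterexample [22] to Sard's theorem. The stagnation points form a set of positive area, and almost every streamline runs into it in finite time.

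After smoothing, the velocity in a square of side $\sqrt\nu$ around a typical stagnation point is of order $\sqrt\nu$. If there were no dissipation, $\beta$ would be constant on that square, in space and in time. The values arriving from upstream would then have to be constant in time as well, which is false for a general datum. The main work is to show that the smoothed flow does carry almost all of its flux to such squares.

### 1.3 Overview of the paper

Section 2 contains the statements and the reduction to a scalar equation. In Section 3 we build the planar field. Section 4 proves anomalous dissipation, and Section 5 the optimality of the exponent. An appendix contains the heat kernel estimates.

**Notations and conventions.** From now on $x=(x_1,x_2)$ is the horizontal variable, and functions on $\mathbb T^2$ are identified with periodic functions on $\mathbb R^2$. The Lebesgue measure of a set $E$ is $|E|$. We write $A\lesssim A'$ when $A\le CA'$ with $C$ independent of $\nu$, of the generation index $m$ and of the parameters $\lambda,\varepsilon$ used below. We write $\lesssim_\varepsilon$ when $C$ may depend on $\varepsilon$.

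## 2 Main results

### 2.1 Statement of the results

We consider data independent of $x_3$ and of $\nu$, of the form
$$
u_0=\Big(\frac v2,\;U\Big),\qquad b_0=\Big(\frac v2,\;B\Big),\tag{2.1}
$$
where $v:\mathbb T^2\to\mathbb R^2$ is continuous and divergence-free, and $U,B\in C^0(\mathbb T^2)$. As shown in Subsection 2.2, system (1.1) then has a unique Leray solution. It is smooth for $t>0$ and bounded uniformly in $\nu$.

We measure the regularity of $v$ by the condition
$$
|v(x)-v(y)|\le C\,|x-y|\,\big|\log|x-y|\big|^p\qquad\text{for }|x-y|\le1/2 .\tag{2.2}
$$

**Theorem 2.1.** *Let $p>2$. There exists a divergence-free field $v$ satisfying (2.2) such that, for all $U,B\in C^0(\mathbb T^2)$, the solutions of (1.1) with datum (2.1) have the following properties.*

*(i) If $U-B$ is not constant, there exists $T>0$ such that $\displaystyle\liminf_{\nu\to0^+}D_\nu(0,T)>0$.*

*(ii) If $U-B$ depends only on $x_1$ and is constant on no interval, for instance if $U=0$ and $B=\sin(2\pi x_1)$, then*
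$$
\liminf_{\nu\to0^+}D_\nu(t_1,t_2)>0\qquad\text{for all }\ 0\le t_1<t_2 .
$$

**Corollary 2.2.** *In case (ii), every weak-$*$ limit point of the solutions is a bounded weak solution of the ideal MHD system with datum (2.1). At every time $t>0$, its energy is strictly smaller than the initial one, and its cross helicity $\int u\cdot b$ is strictly larger.*

The second theorem shows that the range of $p$ cannot be improved.

**Theorem 2.3.** *Let $v$ be any divergence-free field satisfying (2.2) with $p=2$. Then $D_\nu(0,T)\to0$ as $\nu\to0^+$, for all $U,B\in C^0(\mathbb T^2)$ and all $T>0$.*

**Remark 2.4.** Theorem 2.1 also holds for $\delta v$, for any $\delta>0$: replace $(t,\nu)$ by $(\delta t,\nu/\delta)$ in equation (2.3) below. Anomalous dissipation thus occurs for data arbitrarily close, in $C^\gamma$ for any $\gamma<1$, to a fluid at rest in a uniform vertical magnetic field.

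Rotation does not prevent it either. After a Galilean transformation removing the mean velocity, the Coriolis term $e_3\times u$ is a gradient. The same flows therefore solve the rotating system for every Rossby number.

**Remark 2.5.** The equality of viscosity and resistivity, and the presence of a third component, are essential to our method. We prove nothing for other magnetic Prandtl numbers, for purely planar flows, or for general smooth data.

### 2.2 Passing to the Elsässer formulation

For the datum (2.1) we have $\alpha_0=(v,U+B)$ and $\beta_0=(0,0,\theta_0)$, where $\theta_0=U-B$. Let $\theta^\nu$ solve
$$
\partial_t\theta^\nu+V\cdot\nabla\theta^\nu=\nu\Delta\theta^\nu,\qquad V=e^{\nu t\Delta}v,\qquad\theta^\nu|_{t=0}=\theta_0 .\tag{2.3}
$$
Then $\alpha=e^{\nu t\Delta}\alpha_0$, $\beta=(0,0,\theta^\nu)$ and $\pi=0$ solve (1.2), because $(\beta\cdot\nabla)\alpha=\theta^\nu\partial_3\alpha=0$.

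This solution is smooth for $t>0$. By the maximum principle, it is bounded uniformly in $\nu$. It is therefore the only Leray solution [21] with this datum, by the usual weak-strong uniqueness argument.

The heat flow dissipates no energy in the limit, so
$$
D_\nu(t_1,t_2)=\frac\nu2\int_{t_1}^{t_2}\|\nabla\theta^\nu\|_{L^2}^2\,dt+o(1)
=\frac14\Big(\|\theta^\nu(t_1)\|_{L^2}^2-\|\theta^\nu(t_2)\|^2_{L^2}\Big)+o(1).\tag{2.4}
$$
Finally, $V\to v$ uniformly on bounded time intervals, and $\partial_t\theta^\nu$ is bounded in $L^\infty(H^{-2})$. Hence any sequence $\nu\to0^+$ has a subsequence along which $\theta^\nu(t)\rightharpoonup\theta(t)$ for all $t\ge0$. The limit is a bounded weak solution of
$$
\partial_t\theta+\operatorname{div}(\theta v)=0,\qquad\theta|_{t=0}=\theta_0 .\tag{2.5}
$$

## 3 The planar field

### 3.1 Construction

Fix $p>2$, and set
$$
d_m=2^{-m-2}\big(1+(m+1)^{1-p/2}\big),\qquad m\ge0 .
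$$
The interval of generation $0$ is $[0,d_0]=[0,1/2]$. Each interval of generation $m-1$ contains two intervals of generation $m$, of length $d_m$, placed at its two ends. They are separated by a *gap of generation $m$*, whose length is
$$
w_m=d_{m-1}-2d_m\approx2^{-m}m^{-p/2},\qquad w_m\le 2^{-m-1}.
$$
The intervals of generation $m$ are denoted by $I_a$, with $a\in\{0,1\}^m$, where the digit $0$ means "left". The gap of generation $0$ is $(1/2,1)$.

Repeating this periodically gives a Cantor set $K\subset\mathbb R$, with $|K\cap[0,1)|=\lim2^md_m=1/4$.

For $i=1,2$, let $f_i$ be the $1$-periodic function which vanishes on $K$ and is a positive multiple of $\operatorname{dist}(\cdot,K)$ on each gap, normalised as follows:

- on a gap of generation $m\ge1$, the integrals of $f_1$ and $f_2$ are both $\frac23\,4^{-m}$;
- on the gap of generation $0$, the integral of $f_1$ is $\frac23$ and that of $f_2$ is $\sqrt2-\frac13$.

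On a gap of generation $m\ge1$, the slope of $f_i$ is $\frac83\,4^{-m}w_m^{-2}\approx m^p$, and its maximum is $\approx2^{-m}m^{p/2}$. On every gap the slope is at least $1$. We define
$$
g_i(y)=\int_0^yf_i,\qquad H(x)=g_1(x_1)+2g_2(x_2),
$$
$$
v=(\partial_2H,-\partial_1H)=\big(2f_2(x_2),\,-f_1(x_1)\big).\tag{3.1}
$$
The field $v$ is periodic and divergence-free, and $v_1\ge0\ge v_2$. It vanishes exactly on $Z=K\times K$.

To check (2.2), let $r=|x-y|\approx2^{-m}$. The part of $f_i$ carried by the gaps of generation at most $m$ has Lipschitz constant $\lesssim m^p$. The remaining part is $\lesssim2^{-m}m^{p/2}$. This gives (2.2).

Summing the integrals over the gaps, we find
$$
g_i(I_a)=\sum_{j=1}^ma_j4^{-j}+\Big[0,\frac{4^{-m}}3\Big],\qquad H\big(x+(j,k)\big)=H(x)+j+2\sqrt2\,k\tag{3.2}
$$
for $(j,k)\in\mathbb Z^2$.

We call $Q=I_a\times I_{a'}$ a *cell of generation $m$*, and we call the values of $H$ *labels*. By (3.2),
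$$
J_Q:=H(Q)=\sum_{j=1}^m(a_j+2a_j')4^{-j}+[0,4^{-m}].
$$
Thus **the $4^m$ intervals $J_Q$ tile $[0,1]$**. Every $h\in(0,1)$ which is not a dyadic rational determines a nested sequence of cells $Q_m(h)$. They shrink to a point $P(h)\in Z$, with label $h$.

**Lemma 3.1.** *There is $c>0$ such that $g_i(y+r)-g_i(y)\ge c\min(r,r^2)$ for all $y\in\mathbb R$ and $r>0$.*

*Proof.* For $r\ge1$ this follows from periodicity. For $r<1$, choose $m$ with $r/8<2^{-m}\le r/4$. If $[y,y+r]$ contains an interval of generation $m$, or an integer translate of one, the increment is at least $4^{-m}/3$. Otherwise it contains a piece of a gap of length $r/2$, and the increment is at least $r^2/16$. $\square$

### 3.2 Streamlines

The functions $g_i$ are increasing homeomorphisms of $\mathbb R$. So each level set $\Gamma_h=\{H=h\}$ is the graph of a continuous, strictly decreasing function of $x_1$, and the flow runs along it from left to right.

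We discard the countably many $h$ for which some number $h-2\sqrt2\,k$, $k\in\mathbb Z$, is a dyadic rational. The corresponding level sets form a null set.

For any other $h$, formula (3.2) shows that $\Gamma_h$ contains exactly one point of $Z$ in each strip $k\le x_2<k+1$. That point is an integer translate of $P(h')$, where $h'$ is the fractional part of $h-2\sqrt2\,k$.

For $h\in(0,1)$, let $A(h)$ be the component of $\Gamma_h\setminus Z$ which ends at $P(h)$ and lies to its left. These arcs lie in a fixed bounded set. Each $\Gamma_h$ is a chain of closures of integer translates of such arcs.

Put $s=x_1-x_2$. The map $x\mapsto(H,s)$ is a homeomorphism of $\mathbb R^2$. Outside $Z$ it is a $C^1$ diffeomorphism, with Jacobian of modulus $v\cdot\nabla s>0$. The travel time along an arc is $d\tau=ds/(v\cdot\nabla s)$, and therefore
$$
dx=dh\,d\tau\qquad\text{outside }Z.\tag{3.3}
$$
In particular, the total travel time $\tau_*(h)$ along $A(h)$ is integrable on $(0,1)$, hence finite for almost every $h$. For $0<\tau<\tau_*(h)$, let $X(h,\tau)$ be the point of $A(h)$ which needs time $\tau$ to reach $P(h)$.

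We will work in the square $\Omega=(-1/4,3/4)^2$, for which $Z\cap\Omega=Z\cap[0,1/2]^2$.

**Lemma 3.2.** *(a) The image under $H$ of the Lebesgue measure on $\Omega$ is absolutely continuous.*

*(b) For every $t>0$, the set $\{h:\tau_*(h)>t\}$ has positive measure.*

*Proof.* (a) Outside $Z$, this follows from (3.3). Each cell $Q$ of generation $m$ satisfies $|Z\cap Q|=4^{-m}/16=|J_Q|/16$. So the image of the measure on $Z\cap\Omega$ is $dh/16$ on $[0,1]$.

(b) Consider the quadrant $\{x_1>1/2,\ x_2<0\}$ near its vertex $x_*=(1/2,0)$. It is forward invariant and free of stagnation points there, and $|v(x)|\lesssim|x-x_*|$. Hence the points of the quadrant close enough to $x_*$ travel for a time larger than $t$ before meeting $Z$. They form a set of positive area, and we conclude by (3.3). $\square$

Away from $Z$, equation (2.5) is one-dimensional. The following argument is standard [1, 7].

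**Lemma 3.3.** *Let $\theta$ be a bounded weak solution of (2.5). For almost every $h\in(0,1)$, there is a bounded function $\Theta_h$ on $\mathbb R_+$ such that, for almost all $t>0$ and $\tau\in(0,\tau_*(h))$,*
$$
\theta\big(t,X(h,\tau)\big)=\Theta_h(t+\tau),\qquad\Theta_h(\tau)=\theta_0\big(X(h,\tau)\big).
$$

*Proof.* Cover $\mathbb R^2\setminus Z$ by countably many rectangles of the $(H,s)$ coordinates that avoid $Z$. In each of them, test (2.5) against $C^1$ functions $\chi(H)\varrho(t,s)$, with $\varrho$ in a countable dense family.

We have $v\cdot\nabla H=0$, and $\chi$ is arbitrary. So (3.3) gives, for almost every $h$, the weak form of $(\partial_t-\partial_\tau)\theta=0$ on $A(h)$, with datum $\theta_0$. $\square$

### 3.3 Regular cells

A cell lying next to a gap of a much earlier generation sees a large velocity after smoothing. We now show that such cells are rare.

Let $\lambda\ge1$. An interval of generation $m$, with left endpoint $z$, is called *$\lambda$-regular* if
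$$
g_i(z+r)-g_i(z-r)\le\lambda\,4^{-m}(2^mr)^4\qquad\text{for all }r\ge2^{-m},\ i=1,2.\tag{3.4}
$$
A cell is $\lambda$-regular if both of its sides are.

**Lemma 3.4.** *The proportion of cells of generation $m$ which are not $\lambda$-regular is $\lesssim\lambda^{-1/2}$.*

*Proof.* We may assume that $\lambda$ is large, and it is enough to count intervals. Condition (3.4) holds as soon as, for every $k\ge0$, the oscillation of $g_i$ on $[z-r,z+r]$, with $r=2^{k-m}$, is at most $\sigma:=\lambda16^{k-1}4^{-m}$.

This is automatic if $r\ge1$, or if $\sigma$ exceeds a fixed constant. Otherwise, let $j\ge0$ be the least integer with $4^{-j}\le\sigma$, so that $2^j\lesssim\sigma^{-1/2}$. By (3.2), the bound holds if $[z-r,z+r]$ lies in an interval of generation $j$.

If it does not, then $z$ is within distance $r$ of one of the $2^{j+1}$ endpoints of those intervals. The points $z$ are $2^{-m-2}$-separated. So this happens for a proportion $\lesssim2^{j+k-m}\lesssim\lambda^{-1/2}2^{-k}$ of them. Summing over $k$ ends the proof. $\square$

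Let $G_i=e^{\nu t\partial_y^2}g_i$, and $H^\nu(t,x)=G_1(t,x_1)+2G_2(t,x_2)$. Then
$$
V=(\partial_2H^\nu,-\partial_1H^\nu),\qquad\partial_tH^\nu=\nu\Delta H^\nu .
$$
Being averages of translates of $g_i$, the functions $G_i$ satisfy the bound of Lemma 3.1. Moreover, $V_1>0$ for $t>0$.

**Lemma 3.5.** *There is a constant $C_0\ge2$ with the following property. Let $Q$ be a $\lambda$-regular cell of generation $m$, with lower left corner $z$, and let $0<\sqrt{\nu t}\le2^{-m}$. Let $Q^*$ be the square of centre $z$ and half-side $C_0\lambda2^{-m}$. Then*
$$
\big\{x:\ H^\nu(t,x)\in J_Q,\ |x_1-z_1|\le2^{1-m}\big\}\subset Q^*,\tag{3.5}
$$
$$
\sup_{Q^*}|V|\lesssim\frac{\lambda^54^{-m}}{\sqrt{\nu t}},\qquad
\int_{Q^*}|\Delta H^\nu|\lesssim\frac{\lambda^68^{-m}}{\sqrt{\nu t}},\qquad
\int_{Q^*}|V|^2\lesssim\frac{\lambda^{11}32^{-m}}{\sqrt{\nu t}}.\tag{3.6}
$$

*Proof.* Take $x$ in the left-hand side of (3.5). Lemma A.1 with $R=2$ gives
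$$
|G_1(x_1)-g_1(z_1)|+|G_2(z_2)-g_2(z_2)|\lesssim\lambda4^{-m}.
$$
Since $|H^\nu(t,x)-H(z)|\le4^{-m}$, we get $|G_2(x_2)-G_2(z_2)|\lesssim\lambda4^{-m}$. Lemma 3.1 then yields $|x_2-z_2|\lesssim\lambda2^{-m}$, which is (3.5).

The bounds (3.6) follow from Lemma A.1 with $R=C_0\lambda$. For the last one, use $\int(G_i')^2\le\sup G_i'\int G_i'$. $\square$

## 4 Proof of anomalous dissipation

Throughout this section, $v$ is the field (3.1). Theorem 2.1 will follow from a rigidity property.

**Proposition 4.1.** *Let $0\le t_1<t_2$. Assume that, along some sequence $\nu\to0^+$,*
$$
\nu\int_{t_1}^{t_2}\|\nabla\theta^\nu\|_{L^2}^2\,dt\longrightarrow0 .\tag{4.1}
$$
*Then, for almost every $h\in(0,1)$, the function $\tau\mapsto\theta_0(X(h,\tau))$ is constant on $(t_1,t_2)\cap(0,\tau_*(h))$.*

The proof consists in testing (2.3) against an approximation of the indicator function of the *upstream region*
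$$
\mathcal A=\big\{x:\ 0<H(x)<1,\ \ x_1<P_1(H(x))\big\},
$$
where $P_1$ is the first coordinate of $P$.

### 4.1 A multiscale test function

Fix $0<\varepsilon\le\min(1,t_2^{-1/2})$. For $\nu$ small, define $n$ by $\varepsilon/2<2^n\sqrt\nu\le\varepsilon$. For $0\le m\le n$, set
$$
\varepsilon_m=2^m\sqrt\nu,\qquad\lambda_m=\varepsilon_m^{-1/20}.
$$
Lemma 3.5 applies to all generations $m\le n$ and all $t\le t_2$. Also, $\sum_{m\le n}\varepsilon_m^\gamma\le C_\gamma\varepsilon^\gamma$ for every $\gamma>0$.

**Cut-off in the label.** If $h$ belongs to $J_Q$ for a $\lambda_m$-regular cell $Q$ of generation $m$, let
$$
\eta_m(h)=\min\big(1,\ \lambda_m4^m\operatorname{dist}(h,4^{-m}\mathbb Z)\big).
$$
Let $\eta_m(h)=0$ otherwise. Set $\zeta_m=\min(\eta_0,\dots,\eta_m)$ and $\zeta_{n+1}=0$.

The sequence $\lambda_m4^m$ is increasing, so $|\zeta_m'|\le\lambda_m4^m$. By Lemma 3.4,
$$
\big|\{h\in[0,1]:\zeta_n(h)<1\}\big|\lesssim\sum_{m\le n}\lambda_m^{-1/2}\lesssim\varepsilon^{1/40}.\tag{4.2}
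$$

**Cut-off along the streamline.** Let $\xi_m(h)$ be the abscissa of the left side of $Q_m(h)$. It is constant in the interior of each $J_Q$ of generation $m$. It is non-decreasing in $m$ and tends to $P_1(h)$.

Let $\chi_m(h,x_1)$ equal $1$ for $x_1\le\xi_m(h)-2^{-n}$, equal $0$ for $x_1\ge\xi_m(h)$, and be affine in between. Put $\chi_{-1}=0$.

**The test function.** We define
$$
\Phi(h,x_1)=\sum_{m=0}^n(\zeta_m-\zeta_{m+1})\,\chi_m=\sum_{m=0}^n\zeta_m\,(\chi_m-\chi_{m-1}),\tag{4.3}
$$
$$
\varphi(t,x)=\Phi\big(H^\nu(t,x),x_1\big).
$$
The first expression in (4.3) shows that $0\le\Phi\le1$ and that $\Phi$ is non-increasing in $x_1$. In the second one, each term is Lipschitz, because $\zeta_m$ vanishes wherever $\xi_m$ or $\xi_{m-1}$ jumps.

**Lemma 4.2.** *For $0<t\le t_2$, the following properties hold.*

*(a) One has $\sqrt\nu\,\|\nabla\varphi(t)\|_{L^2(\Omega)}\lesssim1+t^{-1/4}$ and $\|\partial_t\varphi(t)\|_{L^1(\Omega)}\lesssim\varepsilon^{13/20}t^{-1/2}$.*

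*(b) One has $V\cdot\nabla\varphi=-L-\sum_QW_Q$, where $\|L(t)\|_{L^1}\lesssim\varepsilon^{1/40}$ and $Q$ runs over the $\lambda_n$-regular cells of generation $n$. Each $W_Q$ is supported in $Q^*$ and satisfies $0\le W_Q\lesssim_\varepsilon t^{-1/2}$. Its integral $\mu_Q\le4^{-n}$ does not depend on time.*

*(c) One has $\displaystyle\lim_{\varepsilon\to0}\ \limsup_{\nu\to0}\ \sup_{t\le t_2}\|\varphi(t)-\mathbf 1_{\mathcal A}\|_{L^1(\Omega)}=0$.*

*Proof.* (a) Let $\varphi_m$ be the contribution of the $m$-th term of the second sum in (4.3).

Suppose that $x\in\Omega$ and $\varphi_m(t,x)\ne0$. Then $H^\nu(t,x)\in J_Q$ for some $\lambda_m$-regular cell $Q$ of generation $m$, and $x_1$ is within $2^{1-m}$ of the left side of $Q$. By (3.5), $x\in Q^*$. There are at most $4^m$ such squares.

Since $\partial_tH^\nu=\nu\Delta H^\nu$, the bounds (3.6) give
$$
\|\partial_t\varphi_m\|_{L^1(\Omega)}\lesssim\lambda_m4^m\cdot\nu\cdot4^m\,\frac{\lambda_m^68^{-m}}{\sqrt{\nu t}}=\frac{\lambda_m^7\varepsilon_m}{\sqrt t}=\frac{\varepsilon_m^{13/20}}{\sqrt t}.
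$$
The gradient of $\varphi_m$ has two parts. The first is bounded by $\lambda_m4^m|V|$ on the squares $Q^*$. The second is bounded by $2^n$, and is carried by at most two strips of width $2^{-n}$ in each $Q^*$. Hence
$$
\nu\|\nabla\varphi_m\|^2_{L^2(\Omega)}\lesssim\nu\,4^m\left(\lambda_m^216^m\,\frac{\lambda_m^{11}32^{-m}}{\sqrt{\nu t}}+4^n\,2^{-n}\lambda_m2^{-m}\right)
=\frac{\lambda_m^{13}\varepsilon_m}{\sqrt t}+\lambda_m\varepsilon_m\varepsilon_n .
$$
The right-hand side is $\lesssim\varepsilon_m^{7/20}(1+t^{-1/2})$. We take square roots and sum over $m$.

(b) Since $V\cdot\nabla H^\nu=0$, the first expression in (4.3) gives
$$
V\cdot\nabla\varphi=-\sum_{m=0}^n(\zeta_m-\zeta_{m+1})(H^\nu)\;V_1\;|\partial_{x_1}\chi_m|(H^\nu,x_1).
$$
Let $L$ collect the terms with $m<n$. Let $W_Q$ be the term $m=n$, restricted to $\{H^\nu\in J_Q\}$.

In the variables $(x_1,h)$, with $h=H^\nu(t,x)$, we have $V_1\,dx=dx_1\,dh$. Moreover, $\int|\partial_{x_1}\chi_m|\,dx_1=1$. Therefore
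$$
\int L\,dx=\int(\zeta_0-\zeta_n)\,dh,\qquad\int W_Q\,dx=\int_{J_Q}\zeta_n\,dh .
$$
The first integral is bounded by (4.2). The support of $W_Q$ is given by (3.5). By (3.6), we have $W_Q\lesssim2^n\lambda_n^54^{-n}(\nu t)^{-1/2}\lesssim_\varepsilon t^{-1/2}$.

(c) Integrating (a) in time, we get $\|\varphi(t)-\varphi(0)\|_{L^1(\Omega)}\lesssim\varepsilon^{13/20}$.

Next, $\varphi(0)=\Phi(H,x_1)$ vanishes where $H\notin(0,1)$, and it equals $\chi_n(H,x_1)$ where $\zeta_n(H)=1$. By (4.2) and Lemma 3.2(a), the measure of the remaining part of $\Omega$ tends to $0$ with $\varepsilon$, uniformly in $\nu$.

Finally, $\chi_n(H,x_1)\to\mathbf 1_{\mathcal A}$ almost everywhere on $\{0<H<1\}$ as $n\to\infty$, because $\xi_n(h)$ increases to $P_1(h)$. $\square$

### 4.2 The flux identity

Assume (4.1). After extraction, let $\theta$ be the weak limit of $\theta^\nu$.

**Lemma 4.3.** *Let $\psi\in C^1_c(\Omega)$, and let $\omega\in C_c^\infty((t_1,t_2))$ satisfy $\int\omega=0$. Then*
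$$
\int\!\!\int_{\mathcal A}\theta\,\big(\omega'\psi+\omega\,v\cdot\nabla\psi\big)\,dx\,dt=0 .\tag{4.4}
$$

*Proof.* Constants may now depend on $\psi$, $\omega$ and $\|\theta_0\|_{L^\infty}$. In particular, $t$ is bounded away from $0$ on the support of $\omega$. Testing (2.3) against $\omega\psi\varphi$, we obtain
$$
\begin{aligned}
\iint\theta^\nu\varphi\,(\omega'\psi+\omega V\cdot\nabla\psi)
={}&\iint\theta^\nu\omega\psi\,(L-\partial_t\varphi)+\nu\iint\omega\,\nabla\theta^\nu\cdot\nabla(\psi\varphi)\\
&+\sum_Q\iint\theta^\nu\omega\psi\,W_Q\;=:\;I_1+I_2+I_3 .
\end{aligned}\tag{4.5}
$$
By Lemma 4.2, $|I_1|\lesssim\varepsilon^{1/40}$. By Lemma 4.2(a) and (4.1), $I_2\to0$. We claim that $I_3\to0$ as well, for each fixed $\varepsilon$.

For fixed $\varepsilon$, the squares $Q^*$ of generation $n$ have side comparable to $\sqrt\nu$. They have bounded overlap and lie in a fixed bounded set. Let $z_Q$ be the centre of $Q^*$, and let $\varrho$ be a smooth probability density supported in the unit disc. Put
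$$
\varrho_Q(x)=4^n\varrho\big(2^n(x-z_Q)\big),\qquad\theta_Q(t)=\int\theta^\nu\varrho_Q\,dx .
$$
The Poincaré inequality on $Q^*$ and the bound $W_Q\lesssim_\varepsilon1$ give
$$
\sum_Q\Big|\int\theta^\nu\psi\,W_Q\,dx-\mu_Q\,\psi(z_Q)\,\theta_Q(t)\Big|\lesssim_\varepsilon\sqrt\nu\,\big(1+\|\nabla\theta^\nu\|_{L^2}\big).\tag{4.6}
$$

On the other hand, (3.6) gives $|V|\lesssim_\varepsilon\sqrt\nu$ on $Q^*$. By equation (2.3),
$$
|\theta_Q'(t)|=\Big|\int\big(\varrho_QV+\nu\nabla\varrho_Q\big)\cdot\nabla\theta^\nu\,dx\Big|\lesssim_\varepsilon4^n\sqrt\nu\int_{Q^*}|\nabla\theta^\nu|\,dx .
$$
Since $\mu_Q\le4^{-n}$, we deduce that
$$
\sum_Q\mu_Q\,|\theta_Q'(t)|\lesssim_\varepsilon\sqrt\nu\,\|\nabla\theta^\nu\|_{L^2}.\tag{4.7}
$$

Now $\omega$ is the derivative of a function compactly supported in $(t_1,t_2)$, and $\mu_Q$ does not depend on time. Using (4.6), integrating by parts in time, and then using (4.7), we find
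$$
|I_3|\lesssim_\varepsilon\sqrt\nu+\Big(\nu\int_{t_1}^{t_2}\|\nabla\theta^\nu\|^2_{L^2}\,dt\Big)^{1/2}\longrightarrow0 .
$$
We let $\nu\to0$ and then $\varepsilon\to0$ in (4.5). By Lemma 4.2(c), this gives (4.4). $\square$

*Proof of Proposition 4.1.* The map $x\mapsto(H,x_1)$ is a homeomorphism. So we can cover $\Omega$ by countably many rectangles of these coordinates that are compactly contained in $\Omega$. In each of them, we apply (4.4) with $\psi=\chi(H)\varrho(x_1)$.

Up to a null set, $\mathcal A\cap\Omega$ is contained in the union of the arcs $A(h)$. Indeed, streamlines are monotone graphs, and $P(h)$ is the only stagnation point of $\Gamma_h$ in $\Omega$.

We may thus use (3.3) and Lemma 3.3. Set $\tilde\varrho(\tau)=\varrho(X_1(h,\tau))$. For $h$ in the support of $\chi$, this is a Lipschitz function which vanishes near $\tau_*(h)$, and $\tilde\varrho(0)=\varrho(P_1(h))$. We get
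$$
\begin{aligned}
0&=\int_0^1\chi(h)\int\!\!\int_0^{\tau_*(h)}\Theta_h(t+\tau)\,(\partial_t-\partial_\tau)\big(\omega(t)\tilde\varrho(\tau)\big)\,d\tau\,dt\,dh\\
&=\int_0^1\chi(h)\,\varrho(P_1(h))\int\Theta_h(t)\,\omega(t)\,dt\,dh .
\end{aligned}
$$
Let $\varrho$ and $\omega$ range over countable dense families, with $\chi$ arbitrary. For almost every $h$, we obtain $\int\Theta_h\,\omega=0$ for all $\omega\in C_c^\infty((t_1,t_2))$ of mean zero.

Hence $\Theta_h$ is almost everywhere constant on $(t_1,t_2)$. By Lemma 3.3, it agrees almost everywhere on $(0,\tau_*(h))$ with the continuous function $\theta_0(X(h,\cdot))$. $\square$

### 4.3 End of the proof

**Theorem 2.1(i).** Suppose that $\liminf D_\nu(0,T)=0$ for every integer $T$. By (2.4) and Proposition 4.1, $\theta_0$ is constant on $A(h)$ for almost every $h$.

Since $\theta_0$ is periodic and continuous, it is then constant on almost every $\Gamma_h$, and so on every $\Gamma_h$. Thus $\theta_0=F(H)$ for a continuous function $F$. By (3.2), $F$ has the periods $1$ and $2\sqrt2$. So $F$ is constant, contrary to the assumption.

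**Theorem 2.1(ii).** The coordinate $x_1$ is strictly monotone along each arc. Therefore $\theta_0(X(h,\cdot))$ is constant on no interval. By Lemma 3.2(b), the interval $(t_1,t_2)\cap(0,\tau_*(h))$ is non-empty for a set of labels of positive measure. So (4.1) cannot hold along any sequence, and we conclude by (2.4).

**Corollary 2.2.** The field $\alpha$ converges to $\alpha_0$ uniformly on bounded time intervals. The nonlinear terms of (1.2) are bilinear in $(\alpha,\beta)$, so they pass to the limit.

By (2.4), Theorem 2.1(ii) and weak lower semicontinuity, $\|\theta(t)\|_{L^2}<\|\theta_0\|_{L^2}$ for all $t>0$. The energy and the cross helicity of the limit are $\frac14\big(\|\alpha_0\|_{L^2}^2\pm\|\theta(t)\|_{L^2}^2\big)$, with the signs $+$ and $-$ respectively. The corollary follows. $\square$

## 5 Absence of anomalous dissipation at the threshold

In this section we prove Theorem 2.3. The main step is a Sard-type property.

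### 5.1 A weak Sard property

**Proposition 5.1.** *Let $H\in C^1(\mathbb R^2)$ be such that $\nabla H$ satisfies (2.2) with $p=2$. Let $Z$ be the set of critical points of $H$ in a closed square with sides parallel to the axes. Then the image under $H$ of the Lebesgue measure on $Z$ is singular.*

*Proof.* **Step 1: gaps.** On a horizontal or vertical line, call *gaps* the bounded components of the complement of $Z$.

Let $F_j$ be the area covered by the horizontal gaps of length in $(2^{-j-1},2^{-j}]$, plus the same quantity for vertical gaps. Then $\sum_jF_j<\infty$. The number of such gaps, integrated over all lines, is at most $2^{j+1}F_j$. Since $\nabla H$ vanishes at the ends of a gap, the integral of $|\nabla H|$ along one of them is $\lesssim j^24^{-j}$ for $j\ge1$.

The sequence $\tilde F_k=\sum_{j\ge0}2^{-|j-k|/2}F_j$ is summable. So $k\tilde F_k\to0$ along a subsequence, to which we restrict ourselves.

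**Step 2: oscillation on segments.** Tile the plane by squares $S$ of side $r=k2^{-k}$. For $x\in Z\cap S$, let $o_1(x)$ be the oscillation of $H$ over the points of $Z\cap S$ on the horizontal line through $x$. Define $o_2(x)$ in the same way with vertical lines.

The horizontal segments of the squares $S$ which contain a gap longer than $2^{-k}$ cover an area
$$
\lesssim r\sum_{j<k}2^jF_j\lesssim k\tilde F_k .
$$
On the other segments, $o_1$ is bounded by the sum of the contributions of the shorter gaps. So the integral of $o_1/r^2$ over them is
$$
\lesssim\frac1r\sum_{j\ge k}j^22^{-j}F_j\lesssim k\tilde F_k .
$$
The same holds for $o_2$. Therefore
$$
\int_Z\min\big(1,o_i/r^2\big)\,dx\longrightarrow0,\qquad i=1,2.\tag{5.1}
$$

**Step 3: oscillation on squares.** Let $x,x'\in Z\cap S$. If $(x_1',x_2)\in Z$, then $|H(x)-H(x')|\le o_1(x)+o_2(x')$.

The pairs with $(x_1',x_2)\notin Z$ have measure at most $r^2e_S$, where $e_S=\min(|S\cap Z|,|S\setminus Z|)$. We have $\sum_Se_S\to0$, because the averages of $\mathbf 1_Z$ on the squares converge to $\mathbf 1_Z$ in $L^1$. Together with (5.1), this gives
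$$
\sum_S\frac1{r^2}\iint_{(Z\cap S)^2}\min\Big(1,\frac{|H(x)-H(x')|}{r^2}\Big)\,dx\,dx'\longrightarrow0 .
$$

The squares with $|Z\cap S|<r^2/2$ contain a vanishing part of $Z$. In each of the others, we can choose a point $x_S$ by averaging, in such a way that
$$
\sum_S\int_{Z\cap S}\min\big(1,|H(x)-H(x_S)|/r^2\big)\,dx\longrightarrow0 .
$$
For any $\eta>0$, the intervals of centre $H(x_S)$ and radius $\eta r^2$ have total length $\lesssim\eta$. They carry all of the image measure except a part tending to $0$. So that measure is singular. $\square$

### 5.2 End of the proof

We use two known facts.

- **Uniqueness** [1]. Let $\tilde H$ be Lipschitz and compactly supported in $\mathbb R^2$. Suppose that it maps the Lebesgue measure on its critical set to a singular measure. Then bounded weak solutions of the continuity equation with velocity $\pm\nabla^\perp\tilde H$ are determined by their initial data.

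- **Superposition** [3, 6]. Consider a bounded, continuous, divergence-free field. Every non-negative weak solution of the continuity equation with finite mass is the family of time marginals of a measure on integral curves. Suppose moreover that bounded solutions are unique. Then, for any such measure whose marginals have bounded densities, almost every curve is determined by its initial point.

Let $v$ be as in Theorem 2.3, and fix $T>0$. Adding a constant, we may assume that $\theta_0\ge0$. Let $\theta\ge0$ be a weak limit of $\theta^\nu$. Represent the solutions $\theta$ and $1$ of the continuity equation by measures $\mathfrak m$ and $\mathfrak m_1$ on integral curves $\gamma:[0,T]\to\mathbb T^2$.

When lifted to $\mathbb R^2$ with one endpoint in the unit square, these curves stay in a fixed ball. Cutting off a stream function of $v$ outside that ball gives a function $\tilde H$. By Proposition 5.1, the uniqueness theorem applies to it.

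The superposition theorem, applied to $\mathfrak m+\mathfrak m_1$, shows that $\mathfrak m=\theta_0(\gamma(0))\,\mathfrak m_1$. Reversing time, $\mathfrak m_1$-almost every curve is also determined by its final point. Hence
$$
\theta(T,\gamma(T))=\theta_0(\gamma(0))\qquad\mathfrak m_1\text{-almost everywhere},
$$
and so $\|\theta(T)\|_{L^2}=\|\theta_0\|_{L^2}$.

This holds for every limit point $\theta$. By (2.4) and weak lower semicontinuity, $D_\nu(0,T)\to0$. Theorem 2.3 is proved. $\square$

## Appendix A – Heat kernel estimates

**Lemma A.1.** *Let $z$ be the left endpoint of a $\lambda$-regular interval of generation $m$. Let $0<\sqrt{\nu t}\le2^{-m}$, $R\ge1$ and $I^*=[z-R2^{-m},z+R2^{-m}]$. Then, for $i=1,2$,*
$$
\sup_{I^*}|G_i-g_i(z)|+\int_{I^*}G_i'+\sqrt{\nu t}\,\Big(\sup_{I^*}G_i'+\int_{I^*}|G_i''|\Big)\lesssim\lambda R^44^{-m}.
$$

*Proof.* Let $N$ be the heat kernel at time $\nu t$. By (3.4),
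$$
|g_i(y)-g_i(z)|\le\lambda4^{-m}(1+2^m|y-z|)^4\qquad\text{for all }y .
$$
The fourth moment of $N$ is $\lesssim(\nu t)^2\le16^{-m}$. This bounds the first term, and hence the second.

For the other two terms, write $G_i'=N*f_i$ and $G_i''=N'*f_i$. Split $f_i\ge0$ over the set $E_1=\{|y-z|\le2R2^{-m}\}$ and the shells
$$
E_k=\{2^{k-1}R2^{-m}<|y-z|\le2^kR2^{-m}\},\qquad k\ge2.
$$
By (3.4), $\int_{E_k}f_i\le\lambda R^416^k4^{-m}$. For $k\ge2$, the shell $E_k$ is at distance at least $2^{k-2}\sqrt{\nu t}$ from $I^*$. So, for all $k\ge1$ and $y\in E_k$,
$$
\sup_{y'\in I^*}N(y'-y)+\int_{I^*}|N'(y'-y)|\,dy'\lesssim\frac{e^{-c4^k}}{\sqrt{\nu t}} .
$$
Summing over $k$ completes the proof. $\square$
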